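\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qtn}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\GL}{GL} \DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SU}{SU} \DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\PO}{PO} \DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Prob}{Prob} \DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Isom}{Isom} \DeclareMathOperator{\pr}{pr}
\newcommand{\bs}{\backslash}
\newcommand{\Z}{\mathbb{Z}} \newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}} \newcommand{\C}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}} \newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Gam}{\Gamma} \newcommand{\gam}{\gamma} \newcommand{\Del}{\Delta}
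\newcommand{\calG}{\mathcal{G}} \newcommand{\calW}{\mathcal{W}}
\newcommand{\bfB}{\mathbf{B}} \newcommand{\bfC}{\mathbf{C}}
\newcommand{\bfF}{\mathbf{F}} \newcommand{\bfG}{\mathbf{G}}
\newcommand{\bfH}{\mathbf{H}} \newcommand{\bfI}{\mathbf{I}}
\newcommand{\bfJ}{\mathbf{J}} \newcommand{\bfK}{\mathbf{K}}
\newcommand{\bfL}{\mathbf{L}} \newcommand{\bfN}{\mathbf{N}}
\newcommand{\bfQ}{\mathbf{Q}} \newcommand{\bfR}{\mathbf{R}}
\newcommand{\bfS}{\mathbf{S}} \newcommand{\bfT}{\mathbf{T}}
\newcommand{\bfU}{\mathbf{U}} \newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\Wb}{\overline{W}}

\title[Monodromy, superrigidity and a Lefschetz theorem]{Monodromy, Superrigidity and a Lefschetz Theorem for Totally Geodesic Submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a finite volume real or complex hyperbolic manifold. We prove that any linear representation of $\pi_1(M)$ in characteristic zero has the largest possible monodromy along all but finitely many maximal totally geodesic submanifolds of dimension at least two. This answers a question of Baldi, Miller, Stover and Ullmo: a geodesically rich representation into a simple adjoint group extends to the ambient Lie group. The main step is to remove the compatibility hypothesis from the superrigidity theorems of Bader, Fisher, Miller and Stover. We also deduce that the first cohomology of $M$, with coefficients in any complex local system, injects into that of each of these submanifolds with finitely many exceptions, and we obtain a rigidity theorem for continuous maps from $M$ to other locally symmetric spaces.
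\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We write $X$ for real hyperbolic space of dimension $n\ge3$ or complex hyperbolic space of complex dimension $n\ge2$, and $G$ for $\Spin(n,1)$ or $\SU(n,1)$ accordingly. Let $\Gam<G$ be a lattice and $M=\Gam\bs X$. A \emph{geodesic submanifold} $Y$ of $M$ is the image of a totally geodesic subspace of $X$, of real dimension at least two, on which its stabilizer $\Gam_Y<\Gam$ acts with finite covolume. A property holds for \emph{almost all} geodesic submanifolds if there are finitely many proper geodesic submanifolds such that every exception lies in one of them. It then holds for all but finitely many maximal ones. A sequence of proper geodesic submanifolds is \emph{generic} if no proper geodesic submanifold contains infinitely many of its terms.

The fundamental group of a smooth projective variety of dimension at least two is generated by that of a smooth hyperplane section. Nothing so strong is true of geodesic submanifolds, since $\Gam_Y$ is not even Zariski dense in $G$. We will show that, as far as linear representations can tell, this is the only defect.

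Suppose that $\Gam$ is arithmetic. Then there is a simply connected $\Q$-almost simple group $\calG$ with $\calG(\R)=G\times G_c$ and $G_c$ compact, such that a finite index subgroup $\Gam'$ of $\Gam$ is the isomorphic image of a finite index subgroup of $\calG(\Z)$. Given a representation $\rho:\Gam\to\GL_N(F)$ over a field of characteristic zero, let $\bfH_\rho$ be the Zariski closure of the graph of $\rho|_{\Gam'}$ in $\calG\times\GL_N$. We take $\Gam'$ to be normal, torsion-free, and so small that $\bfH_\rho$ is connected. Set
\[
\bfK_\rho=\ker(\bfH_\rho\to\calG)\le\GL_N .
\]
This group is connected because $\calG$ is simply connected. It is the smallest normal algebraic subgroup of the connected monodromy group of $\rho$ modulo which $\rho|_{\Gam'}$ extends to $\calG$. Our main result is the following.

\begin{thm}[Lefschetz theorem]\label{thm:main}
Let $\Gam<G$ be an arithmetic lattice and $\rho$ a finite dimensional representation of $\Gam$ over a field of characteristic zero. For almost all geodesic submanifolds $Y$, the Zariski closure of $\Gam_Y\cap\Gam'$ in $\bfH_\rho$ contains $\bfK_\rho$. In particular, the Zariski closure of $\rho(\Gam_Y)$ contains $\bfK_\rho$.
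\end{thm}

In other words, the closure of $\Gam_Y\cap\Gam'$ in $\bfH_\rho$ is the full preimage of its closure in $\calG$. The lattice need not be cocompact or congruence, and $\rho$ need not be semisimple or rigid. Nothing is lost by assuming arithmeticity. Bader, Fisher, Miller and Stover proved that a nonarithmetic $M$ has only finitely many maximal geodesic submanifolds \cite[Thm.\ 1.1]{BFMS1}, \cite[Thm.\ 1.1]{BFMS2}, and hence no generic sequence. Special cases are also due to Margulis--Mohammadi \cite{MM} and Baldi--Ullmo \cite{BU}.

Baldi, Miller, Stover and Ullmo call an unbounded, Zariski dense representation of $\Gam$ into a semisimple group over a local field \emph{geodesically rich} if the dimension of the Zariski closure drops along infinitely many maximal geodesic submanifolds. They asked whether rich representations extend to $G$ \cite[Qtn.\ 1.10]{BMSU}. Theorem~\ref{thm:main} gives the answer.

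\begin{thm}[Rich representations]\label{thm:rich}
Let $\Gam<G$ be a lattice, $k$ a local field of characteristic zero, and $\bfH$ a connected adjoint semisimple $k$-group. Let $\rho:\Gam\to\bfH(k)$ be Zariski dense, with unbounded projection to each $k$-simple factor. Suppose there is a generic sequence $\{Y_i\}$ such that no $\rho(\Gam_{Y_i})$ is Zariski dense. Then the projection of $\rho$ to some $k$-simple factor extends to a continuous homomorphism on $G$. In particular, if $\bfH$ is $k$-simple then $\rho$ extends.
\end{thm}

For a product one cannot expect more than one factor to extend; see Example~\ref{ex:product}. The question was previously answered for the targets allowed by \cite{BFMS1,BFMS2}, which include the nonarchimedean ones. It was also answered for complex submanifolds of ball quotients when $\rho$ is cohomologically rigid or is a factor of a rational variation of Hodge structure. See \cite[Thms.\ 1.13 and 1.17]{BMSU}.

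\medskip

Both theorems rest on a superrigidity statement that places no restriction on the type of the target.

\begin{thm}[Superrigidity]\label{thm:SR}
Let $\Gam<G$ be a lattice and $W<G$ a connected, noncompact, almost simple subgroup. Let $\bfH$ be an absolutely simple adjoint group over a local field $k$ of characteristic zero, and let $\rho:\Gam\to\bfH(k)$ be unbounded and Zariski dense. Let $E$ be a $k$-representation of $\bfH$ with no nonzero fixed vector. If Haar measure on $\Gam\bs G$ lifts to a $W$-invariant measure on $\Gam\bs(G\times\bbP(E))$, then $\rho$ extends to a continuous homomorphism $G\to\bfH(k)$.
\end{thm}

This is proved in \cite[Thm.\ 1.6]{BFMS1} and \cite[Thm.\ 1.3]{BFMS2} when $(k,\bfH)$ is \emph{compatible} with $G$. Compatibility is a restriction on the homomorphisms from a minimal parabolic subgroup $P<G$ to subquotients of $\bfH$, and it is also assumed in Miller's recent infinite volume theorem \cite{Miller}. One incompatible case, $G=\SU(n,1)$ and $\bfH(\R)=\PU(n,1)$, is settled in \cite{BFMS2}.

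Our starting point is the way that case was handled. The measure gives a $W$-invariant, $\Gam$-equivariant map from $G$ to an algebraic variety. By the theory of Bader and Furman \cite{BF}, this map factors through one that is equivariant under all of $P$. The idea of \cite{BFMS2} is that, when compatibility fails, this equivariance can be used to prove that a measurable map is rational. There it shows that a boundary map preserves chains, and a theorem of Pozzetti \cite{Pozzetti} on chain preserving maps gives rationality. We replace the incidence theorem by a second parabolic subgroup. Equivariance makes the original map rational along cosets of $P$. Since $W$ also meets the unipotent radical of the opposite parabolic $P^-$, the map is rational along cosets of $P^-$ as well. In suitable coordinates on $G$, Margulis's lemma on separately rational functions then shows that it is rational.

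Theorem~\ref{thm:main} needs a further ingredient. As in \cite{BFMS1,BFMS2}, and earlier in work of Eskin--Filip--Wright \cite{EFW}, a drop in monodromy along $Y_i$ gives an invariant measure on a flat bundle, and we pass to a limit. For representations that are not semisimple the relevant fibers are noncompact, and all the mass could escape. We prevent this with property $(\tau)$ \cite{Clozel}, through the principle of Gromov and Milman that a spectral gap forces concentration \cite{GM}. Lubotzky used property $(\tau)$ in a related way to pass positive first Betti number to a sublattice \cite{Lub1}.

\medskip

We give two more applications. The first is to cohomology.

\begin{thm}[Restriction of cohomology]\label{thm:H1}
Let $\Gam<G$ be a lattice and $V$ a finite dimensional representation of $\Gam$ in characteristic zero. For almost all geodesic submanifolds $Y$, the restriction $H^1(\Gam,V)\to H^1(\Gam_Y,V)$ is injective. In particular, $H_1(\Gam_Y,\Q)\to H_1(\Gam,\Q)$ is surjective for almost all $Y$.
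\end{thm}

This should be compared with the automorphic Lefschetz theorems of Oda, Venkataramana, Bergeron, Bergeron--Clozel and others \cite{Oda,Venky,Bergeron,BC}. Those results also treat higher degrees, which we do not. They restrict a class to all Hecke translates of a submanifold simultaneously, and their coefficients come from representations of $\calG$. Theorem~\ref{thm:H1} uses a single submanifold and allows any local system.

The second application is to maps. It extends \cite[Thm.\ 1.7]{BFMS2}, where the target is a ball quotient of no larger dimension, and \cite[Thm.\ 1.3]{BMSU}, where the map is a holomorphic immersion of arithmetic ball quotients.

\begin{thm}[Maps preserving geodesic submanifolds]\label{thm:maps}
Let $M$ be the quotient of $X$ by a torsion-free lattice in $\Isom^0(X)$. Let $M'$ be the quotient of an irreducible symmetric space $X'$ of noncompact type by a torsion-free discrete subgroup of $\Isom^0(X')$, and let $f:M\to M'$ be continuous with $f_*\pi_1(M)$ Zariski dense. Suppose that on each member of a generic sequence, $f$ factors up to homotopy through a complete totally geodesic immersion of positive codimension. Then $f$ is homotopic to a finite covering that is a local isometry after scaling.
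\end{thm}

The paper is arranged as follows. Section~\ref{sec:prelim} contains the equidistribution and concentration results that we need. In \S\ref{sec:rational} we prove that $W$-invariant equivariant maps are rational, and in \S\ref{sec:SR} we deduce Theorem~\ref{thm:SR}. These two sections do not use arithmeticity. Theorem~\ref{thm:main} is proved in \S\ref{sec:main}. In \S\ref{sec:final} we prove Theorems~\ref{thm:rich}, \ref{thm:H1} and~\ref{thm:maps}, and end with examples and a question.

\section{Preliminaries on geodesic submanifolds}\label{sec:prelim}

\subsection{Standard subgroups and arithmetic models}\label{ssec:models}

Fix $o\in X$. There is a finite list of connected, noncompact, almost simple subgroups $W\le G$, called \emph{standard}, which represent all such subgroups up to conjugacy and are stable under the Cartan involution at $o$. The totally geodesic subspaces of dimension at least two are the sets $gWo$. The stabilizer of $Wo$ is $N_G(W)$, and $N_G(W)/W$ is compact. See \cite[\S3]{BFMS1} and \cite[\S2.1]{BFMS2}. We write $\Wb$ for the group of real points of the Zariski closure of $W$. It contains $W$ with finite index.

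\begin{defn}
Let $T\le G$ be a closed subgroup and $Z$ a Borel $\Gam$-space. A \emph{$T$-map} to $Z$ is a measurable map $\phi:G\to Z$ such that, for all $\gam\in\Gam$ and $t\in T$, we have $\phi(\gam gt)=\gam\phi(g)$ for almost every $g$.
\end{defn}

For the rest of this section $\Gam$ is a torsion-free subgroup of finite index $d$ in $\calG(\Z)$, identified with its image in $G$. We fix a generic sequence $\{Y_i\}$ in which $Y_i$ is the image of $g_iWo$ for a single standard subgroup $W$, and we put $W_i=g_iWg_i^{-1}$.

\begin{lemma}\label{lem:model}
There are a simply connected $\Q$-almost simple group $\calW_i$ and a $\Q$-morphism $j_i:\calW_i\to\calG$ with finite kernel such that $j_i(\calW_i(\R))$ is an almost direct product of $W_i$ and a compact group.
\end{lemma}

\begin{proof}
The group $\Gam_{Y_i}$ is a lattice in $N_G(W_i)\times G_c$. Consider the identity component of its Zariski closure in $\calG$. It is a $\Q$-group, and by Borel density it contains $W_i$. So it is reductive and $W_i$ is its only noncompact factor. Its quotient by the $\Q$-almost simple factor containing $W_i$ has compact real points and a Zariski dense arithmetic subgroup, and is therefore trivial. Take $\calW_i$ to be the simply connected cover.
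\end{proof}

Thus $\calW_i(\R)$ is the product of a connected compact group and a finite cover of $W$ that does not depend on $i$. We denote this cover by $W$ as well, so that $j_i(w)=g_iwg_i^{-1}$. Define lattices in $\calW_i(\R)$ by
\[
\Lambda_i=\calW_i(\Q)\cap j_i^{-1}(\calG(\Z)),\qquad \Del_i=\calW_i(\Q)\cap j_i^{-1}(\Gam).
\]
Then $\Lambda_i$ is a congruence subgroup, $[\Lambda_i:\Del_i]\le d$, the group $\Del_i$ is Zariski dense in $\calW_i$, and $j_i(\Del_i)\le\Gam_{Y_i}$. We let $\Del_i$ act on $\Gam$-spaces through $j_i$.

Let $m_i$ be the invariant probability measure on $\Omega_i=\Del_i\bs\calW_i(\R)$. For $x\in\calW_i(\R)$ let $q_i(x)$ be the $G$-component of $j_i(x)g_i$, so that
\[
q_i(\delta xw)=\delta\, q_i(x)\,w\qquad(\delta\in\Del_i,\ w\in W).
\]
Let $\mu_i$ be the image of $m_i$ in $\Gam\bs G$ under $q_i$.

\subsection{Equidistribution and limits of invariant measures}

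The following is essentially contained in \cite{BFMS1,BFMS2}, where maximal submanifolds are considered.

\begin{prop}\label{prop:equi}
The measures $\mu_i$ converge to the Haar probability measure on $\Gam\bs G$.
\end{prop}

\begin{proof}
Being Zariski dense, $\Del_i$ projects densely to the compact factor of $\calW_i(\R)$. So $\mu_i$ is a homogeneous, $W$-ergodic measure. Let $\mu$ be the weak-$*$ limit of a subsequence. We use the theorem of Mozes--Shah \cite{MS} together with nondivergence, in the form given in \cite[Thm.\ 3.3]{BFMS1} and \cite[Cor.\ 8.4, Thm.\ 8.5]{BFMS2}. It says that $\mu$ is the invariant probability measure on a closed orbit $\Gam hS$ of its stabilizer $S\ge W$, and that for large $i$ there is $h_i\in G$ with
\[
\supp\mu_i\subseteq\Gam hSh_i\quad\text{and}\quad h_iWh_i^{-1}\le S .
\]
Suppose $S\ne G$. Then $So$ is totally geodesic and $hSo$ covers a proper geodesic submanifold; see \cite[\S3.1]{BFMS1} and \cite[Lem.\ 8.2]{BFMS2}. The limit set of $h_iWh_i^{-1}$ is the ideal boundary of $h_iWo$, and it lies in the ideal boundary of $So$. Hence $h_iWo\subseteq So$. Since $g_i\in\Gam hSh_i$, we get $g_iWo\subseteq\Gam hSo$ for infinitely many $i$. This contradicts genericity.
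\end{proof}

In particular, for each $\epsilon>0$ some compact subset of $\Gam\bs G$ has $\mu_i$-measure at least $1-\epsilon$ for all $i$.

Let $Z$ be a locally compact, second countable $\Gam$-space, and let $\eta_i$ be a $\Del_i$-invariant probability measure on $Z$, such as the mass at a fixed point. The product of Haar measure with $\eta_i$ descends to a probability measure on $\Del_i\bs(\calW_i(\R)\times Z)$. Let $\nu_i$ be its image in $\Gam\bs(G\times Z)$ under $q_i\times\mathrm{id}$.

\begin{lemma}\label{lem:limit}
Suppose that some compact subset of $\Gam\bs(G\times Z)$ has $\nu_i$-measure bounded away from zero for infinitely many $i$, as is automatic when $Z$ is compact. Then there is a $\Wb$-map to $\Prob(Z)$.
\end{lemma}

\begin{proof}
A subsequence of $\{\nu_i\}$ has a nonzero $W$-invariant weak-$*$ limit $\nu$. By Proposition~\ref{prop:equi} the projection of $\nu$ to $\Gam\bs G$ is dominated by Haar measure, so by Moore's ergodicity theorem it is a multiple of Haar measure. Disintegrating the lift of $\nu$ to $G\times Z$ gives a $W$-map to $\Prob(Z)$. Now average over $\Wb/W$.
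\end{proof}

\subsection{Concentration}

We need property $(\tau)$ in its uniform version \cite{Clozel}, \cite[\S6]{EMV}. Let $\bfS$ be a simply connected, absolutely almost simple group over a number field $F$, isotropic at a place $v$. The statement is that $\bfS(F_v)$ acts on $L^2_0(\bfS(F)\bs\bfS(\mathbb{A}_F))$ with a spectral gap depending only on the isomorphism class of $\bfS(F_v)$.

Each $\calW_i$ is the restriction of scalars of such a group with $\bfS(F_v)=W$. By strong approximation, there are therefore a compactly supported probability measure $\omega$ on $W$ and a constant $\kappa$, both independent of $i$, such that
\begin{equation}\label{eq:gap}
\Big\|u-\int u\Big\|_2^2\le\kappa\int_W\|wu-u\|_2^2\,d\omega(w)\qquad\text{for all }u\in L^2(\Lambda_i\bs\calW_i(\R)).
\end{equation}
We do not claim this for $\Omega_i$, since $\Del_i$ need not be congruence. The next lemma is a sufficient substitute.

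Call a sequence of measurable functions $f_i:\Omega_i\to\R$ \emph{tame} if, for all compact sets $C_1\subseteq\Gam\bs G$ and $C_2\subseteq W$, the quantity $|f_i(xw)-f_i(x)|$ is bounded independently of $i$ when $\Gam q_i(x)\in C_1$ and $w\in C_2$.

\begin{lemma}\label{lem:conc}
If $\{f_i\}$ is tame, there are $c_i\in\R$ and $r>0$ such that $m_i\{|f_i-c_i|\le r\}\ge1/(2d)$ for all $i$.
\end{lemma}

\begin{proof}
The covering $\Omega_i\to\Lambda_i\bs\calW_i(\R)$ is $W$-equivariant and has degree at most $d$. Let $\bar f_i(y)$ be the minimum of $f_i$ on the fiber over $y$, and let $c_i$ be a median of $\bar f_i$. Given $\epsilon>0$, choose a compact set $C_1$ with $\mu_i(C_1)\ge1-\epsilon$ for all $i$. For $y$ outside a set of measure $d\epsilon$, the whole fiber over $y$ maps into $C_1$. For these $y$ and for $w\in\supp\omega$ we have $|\bar f_i(yw)-\bar f_i(y)|\le b$, with $b$ independent of $i$.

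Let $u$ be either of the two functions $\min\{1,(\bar f_i-c_i)^\pm/r\}$. It vanishes on a set of measure at least $1/2$, so $(\int u)^2\le\|u\|_2^2/2$. By \eqref{eq:gap},
\[
\|u\|_2^2\le2\Big\|u-\int u\Big\|_2^2\le2\kappa\,(d\epsilon+b^2/r^2).
\]
Choose $\epsilon$ and then $r$ so that the right side is at most $1/4$. Then $|\bar f_i-c_i|\le r$ on a set of measure at least $1/2$. Each point of this set has a preimage where $|f_i-c_i|\le r$.
\end{proof}

\section{Rationality of equivariant maps}\label{sec:rational}

In this section and the next, $\Gam<G$ is any lattice, $W$ is a standard subgroup, and $k$ is a local field of characteristic zero. Let $\bfG$ be the simply connected real algebraic group with $\bfG(\R)=G$. Let $\bfB$ be a linear algebraic $k$-group acting on a quasi-projective $k$-variety $\bfZ$, and let $\Gam$ act on $\bfZ(k)$ through a homomorphism $\rho:\Gam\to\bfB(k)$. No assumption is made on $\bfB$ or on $\rho$.

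\begin{prop}\label{prop:rational}
Let $\phi$ be a $\Wb$-map to $\bfZ(k)$.
\begin{enumerate}
\item If $k$ is nonarchimedean, then $\phi$ is essentially constant.
\item If $k=\R$, then $\phi$ agrees almost everywhere with a rational map. For almost every $g$, the point $\phi(g)$ is fixed by all $b\in\bfB$ such that $(1,b)$ lies in the Zariski closure of the graph of $\rho$ in $\bfG\times\bfB$.
\end{enumerate}
\end{prop}

The proof is in \S\ref{ssec:rationalpf}, after two preparatory subsections.

\subsection{Algebraic representations}

The next lemma is the simplest case of the construction of the \emph{gate} by Bader and Furman \cite{BF}. We include the short argument.

\begin{lemma}\label{lem:gate}
Let $T<G$ be closed and noncompact, and let $\phi$ be a $T$-map to $\bfZ(k)$. Then $\phi=\pi\circ\psi$, where $\psi$ is a $T$-map to $(\bfB/\bfJ)(k)$ for a $k$-subgroup $\bfJ\le\bfB$ and $\pi:\bfB/\bfJ\to\bfZ$ is an equivariant $k$-morphism, and there is a continuous homomorphism $\tau:N_G(T)\to(N_\bfB(\bfJ)/\bfJ)(k)$ such that
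\[
\psi(gh)=\psi(g)\tau(h)\qquad\text{for all $h\in N_G(T)$ and almost every $g$.}
\]
\end{lemma}

\begin{proof}
The group $\Gam$ is ergodic on $G/T$, and orbits of $\bfB(k)$ on $k$-varieties are locally closed \cite[Thms.\ 2.2.6 and 3.1.3]{Zimmer}. So every $T$-map to a $\bfB$-variety takes almost all of its values in one orbit. Choose $\bfJ$ minimal among the $k$-subgroups for which there is a $T$-map $\psi$ to $\bfB(k)/\bfJ(k)$.

Let $\phi'$ be any $T$-map to a $\bfB$-variety. Then $(\psi,\phi')$ takes values in the orbit of a point $(e\bfJ,z)$, and by minimality $\bfJ$ fixes $z$. Hence $\phi'$ is the composition of $\psi$ with a unique equivariant morphism, namely $b\bfJ\mapsto bz$. Taking $\phi'=\phi$ gives $\pi$. Taking $\phi'(g)=\psi(gh)$ gives an equivariant endomorphism of $\bfB/\bfJ$, which is right multiplication by an element $\tau(h)$ of $(N_\bfB(\bfJ)/\bfJ)(k)$. By uniqueness $\tau$ is a homomorphism. By Fubini's theorem it is measurable, and so it is continuous.
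\end{proof}

\subsection{Opposite parabolic subgroups}

Let $A\cong\R^*$ be the group of real points of a maximal $\R$-split torus in $\Wb$. It is also maximal split in $G$. Let $L$ be its centralizer, and let $P=UL$ and $P^-=U^-L$ be the two minimal parabolic subgroups containing $L$, with unipotent radicals $U$ and $U^-$. We have $L=C\times A^0$, where $C$ is compact and connected and $C\cap A=\{\pm1\}$. Both $W\cap U$ and $W\cap U^-$ are noncompact.

A function is \emph{essentially rational} if it agrees almost everywhere with a rational function. For Euclidean spaces the following lemma is due to Margulis; see \cite[Thm.\ 3.4.4]{Zimmer}.

\begin{lemma}\label{lem:separate}
Let $S_1$ and $S_2$ be the groups of real points of connected real algebraic groups, and let $f:S_1\times S_2\to\R$ be measurable. Suppose that $f(x,\cdot)$ is essentially rational for almost every $x$ and $f(\cdot,y)$ is essentially rational for almost every $y$. Then $f$ is essentially rational.
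\end{lemma}

\begin{proof}
Let $b_1,b_2,\dots$ be a basis of the regular functions on $S_2$, and consider the countable family of functions $b_j(y)$ and $f(x,y)b_j(y)$. For almost every $x$, some finite subfamily is linearly dependent as functions of $y$ modulo null sets. Choose a subfamily $h_1,\dots,h_r$ of least size that is dependent for all $x$ in a set $S'$ of positive measure. Then $\det(h_s(x,y_t))_{s,t\le r}$ vanishes almost everywhere on $S'\times S_2^r$, while the minor with $s,t<r$ does not.

By Fubini's theorem we can fix $y_1,\dots,y_{r-1}$ such that each $f(\cdot,y_t)$ is essentially rational, the minor is nonzero on a set $S''\subseteq S'$ of positive measure, and the determinant vanishes for almost every $(x,y_r)\in S''\times S_2$. Expanding it along the last column gives $p+fq=0$ almost everywhere on $S''\times S_2$. Here $p$ and $q$ are combinations of the $b_j(y)$ with coefficients rational in $x$, and these coefficients are not all zero. Hence $q\ne0$, and $f=-p/q$ almost everywhere on $S''\times S_2$. For almost every $y$, both sides are essentially rational in $x$ and agree on a set of positive measure. So they agree almost everywhere.
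\end{proof}

\begin{lemma}\label{lem:two}
Let $f:G\to\R$ be measurable. If the restrictions of $f$ to $gP$ and to $gP^-$ are essentially rational for almost every $g$, then $f$ is essentially rational.
\end{lemma}

\begin{proof}
For $(v,u)$ in a nonempty Zariski open subset of $U^-\times U$ there is a unique $u'\in U$ with $v^{-1}u\in u'P^-$, and $u'$ depends rationally on $(v,u)$. The element $s(v,u)=vu'$ satisfies $s(v,u)P=vP$ and $s(v,u)P^-=uP^-$. Consider
\[
\Phi:U^-\times U\times L\dashrightarrow G,\qquad\Phi(v,u,l)=s(v,u)\,l .
\]
This map is birational: from a general $g$ we recover $v$ and $u$ by $gP=vP$ and $gP^-=uP^-$, and then $l=s(v,u)^{-1}g\in P\cap P^-=L$. It restricts to birational maps
\[
\{v\}\times U\times L\dashrightarrow vP\qquad\text{and}\qquad U^-\times\{u\}\times L\dashrightarrow uP^- .
\]
Thus $f\circ\Phi$ is essentially rational in $(u,l)$ for almost every $v$. It is also essentially rational in $(v,l)$ for almost every $u$, hence in $v$ for almost every $(u,l)$. Apply Lemma~\ref{lem:separate} with $S_1=U^-$ and $S_2=U\times L$.
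\end{proof}

\subsection{Proof of Proposition~\ref{prop:rational}}\label{ssec:rationalpf}

Let $T$ be the center of $U$. Then $A^0T$ normalizes $W\cap U$, and $P$ normalizes $T$. As in \cite[Prop.\ 5.1]{BFMS2}, we climb from $W\cap U$ to $P$ through normalizers. Apply Lemma~\ref{lem:gate} to $\phi$ and the subgroup $W\cap U$, obtaining $\bfJ$, $\psi$, $\pi$ and $\tau$.

Suppose that $k$ is nonarchimedean. Then $\tau$ is trivial on the connected group $T$, so $\phi$ is a $T$-map. A second application of the lemma shows in the same way that $\phi$ is a $P$-map. By symmetry it is a $P^-$-map. Since $P$ and $P^-$ generate $G$, this proves (1).

Now let $k=\R$. A continuous homomorphism from $A^0T$ to a real linear algebraic group is regular on $T$. Indeed, the Lie algebra of $T$ is the derived algebra of that of $A^0T$, so its image consists of nilpotent matrices by Lie's theorem. The same holds with $U$ in place of $T$. A continuous homomorphism from the compact group $C$ is also regular.

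Let $\bfT<\bfG$ be the Zariski closure of $T$. It acts algebraically on $\bfG\times\bfB/\bfJ$ by $(g,z)t=(gt,z\tau(t))$, commuting with the left action of $\bfG\times\bfB$. The quotient is the homogeneous variety
\[
\bfZ'=(\bfG\times\bfB)\big/\{(t,b)\in\bfT\times N_\bfB(\bfJ)\ :\ b\bfJ=\tau(t)\},
\]
a bundle over $\bfG/\bfT$. Its pullback to $\bfG$ is a closed subvariety $\bfF\subseteq\bfG\times\bfZ'$, and $(g,z)\mapsto(g,[g,z])$ is an isomorphism from $\bfG\times\bfB/\bfJ$ onto $\bfF$. So there is a morphism $\beta:\bfF\to\bfZ$ with $\beta(g,[g,z])=\pi(z)$.

Put $\Psi(g)=[g,\psi(g)]$. This is a $T$-map to $\bfZ'(\R)$ for the homomorphism $\gam\mapsto(\gam,\rho(\gam))$, and $\phi(g)=\beta(g,\Psi(g))$. Apply Lemma~\ref{lem:gate} to $\Psi$. We get $\Psi=\pi'\circ\psi'$, with $\psi'$ equivariant under a continuous homomorphism $\tau'$ defined on $P$. Recall that $\phi$ is $A$-invariant. By Fubini's theorem, for almost every $g$,
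\begin{equation}\label{eq:coset}
\phi(guca)=\beta\big(guc,\ \pi'(\psi'(g)\tau'(u)\tau'(c))\big)
\end{equation}
for almost every $(u,c,a)\in U\times C\times A$. The argument of $\beta$ is a regular function of $(u,c)$. It lies in $\bfF$ almost everywhere, hence everywhere. So the right side of \eqref{eq:coset} is regular on $U\times C$. By the left side, it is unchanged when $c$ is multiplied by an element of $C\cap A$. As $C/(C\cap A)=L/A$ as real algebraic groups, it defines a regular map on $U\times L/A$. Therefore $\phi$ is essentially rational on $gP$.

The same argument applies to $P^-$. Real projective space embeds biregularly in an affine space, so we can apply Lemma~\ref{lem:two} to the coordinates of $\phi$. Thus $\phi$ is essentially rational.

We finish with another argument of Margulis \cite[Lem.\ 5.1.3]{Zimmer}. The Zariski closure of the graph of the rational map $\phi$ in $\bfG\times\bfZ$ is preserved by every $(\gam,\rho(\gam))$, and so by the Zariski closure of these elements. If $(1,b)$ preserves it, then $b\phi(g)=\phi(g)$ wherever $\phi$ is regular. This proves (2). \qed

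\section{The proof of Theorem~\ref{thm:SR}}\label{sec:SR}

We prove Theorem~\ref{thm:SR} in a form that allows any target group, as this is what \S\ref{sec:main} requires. We use two facts about a finite dimensional $k$-vector space $E$, which go back to Furstenberg and Zimmer; see \cite[\S3.2]{Zimmer} and \cite{BDL}.
\begin{itemize}
\item[(F1)] The orbits of $\GL(E)$ on $\Prob(\bbP(E))$ are locally closed.
\item[(F2)] For $\eta\in\Prob(\bbP(E))$, let $\bfI_\eta\le\GL(E)$ be the algebraic group fixing $\supp\eta$ pointwise. Then $\bfI_\eta(k)$ is normal and cocompact in the stabilizer $S_\eta$ of $\eta$.
\end{itemize}

Let $k$ be $\C$ or nonarchimedean, $\bfH$ a connected linear algebraic $k$-group, and $\rho:\Gam\to\bfH(k)$ Zariski dense. Let $E$ be a representation of $\bfH$ and $g\mapsto\nu_g$ a $\Wb$-map to $\Prob(\bbP(E))$. The smallest closed set $\Sigma\subseteq\bbP(E)$ with $\nu_g(\Sigma)=1$ for almost every $g$ is $\Gam$-invariant. So the algebraic subgroup $\bfN_\nu\le\bfH$ fixing $\Sigma$ pointwise is normal.

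\begin{prop}\label{prop:support}
With this notation the following hold.
\begin{enumerate}
\item If $k$ is nonarchimedean, then $\rho(\Gam)$ is bounded in $(\bfH/\bfN_\nu)(k)$.
\item If $k=\C$, let $R$ be the real Zariski closure of the graph of $\rho$ in $G\times\bfH(\C)$, and let $R_0=R\cap\bfH(\C)$. Then $R_0$ has compact image in $(\bfH/\bfN_\nu)(\C)$. In particular, $\bfN_\nu$ contains the unipotent elements of $R_0$.
\end{enumerate}
\end{prop}

\begin{proof}
By (F1) and ergodicity, we may regard $\nu$ as a $\Wb$-map to a single orbit $\GL(E)/S_\eta$.

Suppose that $k$ is nonarchimedean, and let $\bfB$ be the normalizer of $\bfI_\eta$ in $\GL(E)$. The induced $\Wb$-map to $(\GL(E)/\bfB)(k)$ is constant by Proposition~\ref{prop:rational}. After translating $\eta$, we may therefore assume that $\rho(\Gam)$ acts through $\bfB(k)$ and that $\nu$ takes values in $\bfB(k)/S_\eta$. Then $\bfI_{\nu_g}=\bfI_\eta$ almost everywhere, so $\bfI_\eta$ fixes $\Sigma$ pointwise.

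By (F2), the image of $S_\eta$ in the totally disconnected group $\bfB(k)/\bfI_\eta(k)$ lies in a compact open subgroup $O$. We obtain a $\Wb$-map to the countable set $D$ of cosets of $O$. Its graph is a $W$-invariant set of finite measure in $\Gam\bs(G\times D)$, so it is $G$-invariant by the Howe--Moore theorem. The map is thus constant, and $\Gam$ maps into a conjugate of $O$. The homomorphism $\bfH\to\bfB/\bfI_\eta$ induces a closed embedding modulo its kernel, and this kernel lies in $\bfN_\nu$. This proves (1).

Suppose that $k=\C$. Compact linear groups are real algebraic, so $S_\eta$ is real algebraic by (F2). After restriction of scalars, Proposition~\ref{prop:rational} shows that $R_0$ preserves $\nu_g$ for almost every $g$. Let $R_0^+$ be generated by the unipotent subgroups of $R_0$ and the identity components of its $\R$-split tori. These have trivial image in the compact real algebraic group $S_{\nu_g}/\bfI_{\nu_g}(\C)$. So $R_0^+$ fixes $\Sigma$ pointwise. Since $R_0/R_0^+$ is compact, (2) follows.
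\end{proof}

\begin{cor}\label{cor:onto}
Let $\theta:\bfH\to\bfQ$ be a surjective $k$-morphism, where $\bfQ$ is either $\Gm$ or absolutely simple and adjoint. If $\theta\circ\rho$ is unbounded and does not extend continuously to $G$, then $\theta(\bfN_\nu)=\bfQ$.
\end{cor}

\begin{proof}
Otherwise $\theta(\bfN_\nu)$ is finite. If $k$ is nonarchimedean, this contradicts Proposition~\ref{prop:support}(1). Let $k=\C$, and let $R'$ be the real Zariski closure of the graph of $\theta\circ\rho$. It projects onto $G$ by Borel density. The kernel $R_0'$ of this projection contains $\theta(R_0)$ with finite index, so it is compact.

If $\bfQ=\Gm$, the homomorphism $G=R'/R_0'\to\C^*/R_0'$ is trivial, and $\theta\circ\rho$ is bounded. If $\bfQ$ is simple, then $R_0'$ is trivial or Zariski dense over $\C$, because $\theta(\rho(\Gam))$ normalizes it. In the first case $R'$ is the graph of a continuous extension. In the second, $R_0'$ is a compact real form of $\bfQ$. It is then its own normalizer, so $\theta\circ\rho$ is bounded. Each case contradicts the hypothesis.
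\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SR}]
We may assume that $W$ is standard. If $k=\R$ we may extend scalars to $\C$, since an extension $G\to\bfH(\C)$ of $\rho$ is real algebraic and so takes values in $\bfH(\R)$ by Borel density. Disintegrating the measure and averaging over $\Wb/W$ gives a $\Wb$-map $\nu$ to $\Prob(\bbP(E))$. If $\rho$ did not extend, Corollary~\ref{cor:onto} would give $\bfN_\nu=\bfH$. Then $\bfH$ would fix a line in $E$, and hence a nonzero vector.
\end{proof}

\begin{rem}
The proof of arithmeticity in \cite{BFMS2} uses nonabelian Hodge theory to exclude complex places of the trace field, where the target is $\PGL_{n+1}(\C)$. Theorem~\ref{thm:SR} covers this target, so that input can be avoided.
\end{rem}

\section{The proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{Setup}\label{ssec:setup}

Suppose that the theorem fails. There are only countably many geodesic submanifolds, so we can choose a generic sequence $\{Y_i\}$ of exceptions. We replace $\Gam$ by $\Gam'$ and pass to a subsequence, so as to be in the situation of \S\ref{ssec:models}.

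Write $\bfH=\bfH_\rho$ and $\bfK=\bfK_\rho$, and view $\Gam$ as a Zariski dense subgroup of $\bfH$. Let $\bfH_i\le\bfH$ be the Zariski closure of the image of $\Del_i$. We will show that $\bfK\le\bfH_i$ for all but finitely many $i$, which is a contradiction.

Let $\bfU$ be the unipotent radical of $\bfH$. It lies in $\bfK$, and $\bfR=\bfK/\bfU$ is connected and reductive. Since $\calG$ is simply connected,
\[
\bfL:=\bfH/\bfU=\calG\times\bfR .
\]
Let $\bfL_i$ be the image of $\bfH_i$ in $\bfL$. Its projection to $\calG$ is $j_i(\calW_i)$.

As $\Gam$ is finitely generated, we may assume that $F$ is a finitely generated subfield of $\C$. We enlarge it so that $\bfL$ is split over $F$. All the groups $\bfH_i$ are defined over $F$.

\begin{lemma}\label{lem:place}
Let $\theta:\bfH\to\bfQ$ be an $F$-morphism with $\theta(\bfK)=\bfQ$, where $\bfQ$ is $\Gm$ or absolutely simple and adjoint. Then $F$ embeds in a local field $k\ne\R$ such that $\theta(\bfN_\nu)=\bfQ$ for every $k$-representation $E$ of $\bfH$ and every $\Wb$-map $\nu$ to $\Prob(\bbP(E))$.
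\end{lemma}

\begin{proof}
In a faithful representation of $\bfQ$, some element of $\theta(\Gam)$ has an eigenvalue that is not a root of unity. Indeed, only finitely many roots of unity have bounded degree over $F$. So otherwise the characteristic polynomial would take finitely many values on $\theta(\Gam)$, and would be constant on $\bfQ$. By \cite[Lem.\ 4.1]{Tits}, $F$ embeds in a local field $k$ over which $\theta(\Gam)$ is unbounded, and we may replace $\R$ by $\C$.

A continuous extension of $\theta|_\Gam$ to $G$ would be nontrivial, forcing $k=\C$. It would then be algebraic, since $\bfG$ is simply connected. By Zariski density $\theta$ would factor through $\calG$, contrary to $\theta(\bfK)=\bfQ$. Now apply Corollary~\ref{cor:onto}.
\end{proof}

We fix a continuous function $\xi\ge0$ on $G$ whose $\Gam$-translates form a locally finite partition of unity. We will also use repeatedly that an affine action of a reductive group in characteristic zero has a fixed point over the field of definition.

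\subsection{Affine actions with arithmetic linear part}

\begin{prop}\label{prop:affine}
Let $V$ be a complex representation of $\calG$. Suppose that $\Gam$ acts affinely on $V$ through a Zariski dense homomorphism $\Gam\to V\rtimes\calG(\C)$ lifting the inclusion. Then only finitely many $\Del_i$ preserve a proper affine subspace of $V$.
\end{prop}

\begin{proof}
Suppose that infinitely many do. We first reduce to an action defined over $\Q$. The representation $V$ is defined over a number field and $\Gam$ is finitely generated. So the translation parts of $\Gam$ lie in a finite dimensional $\Q$-subspace $V_0\subseteq V$ on which $\calG$ acts by a $\Q$-representation. If the Zariski closure of $\Gam$ in $V_0\rtimes\calG$ meets $V_0$ in $V_1$, then it fixes a rational point of $V_0/V_1$. After moving the origin and replacing $V_0$ by $V_1$, we may thus assume that $\Gam$ is Zariski dense in $V_0\rtimes\calG$. The natural map $V_0\otimes\C\to V$ is onto, since its image is $\Gam$-invariant. Hence infinitely many $\Del_i$ preserve a proper affine subspace of $V_0\otimes\C$.

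For these $i$, the Zariski closure of the image of $\Del_i$ meets $V_0$ in a proper $\calW_i$-invariant $\Q$-subspace. Let $D_i$ be a maximal proper $\calW_i$-invariant $\Q$-subspace containing it. The closure acts on the affine space $V_0/D_i$ through $j_i(\calW_i)$, so $\Del_i$ preserves a coset $b_i+D_i$. From now on $V$ denotes $V_0\otimes\R$, and $D_i$ is regarded as a real subspace. We pass to a subsequence as needed.

Choose an inner product on $V$ that is invariant under $G_c$ and for which the Cartan involution of $G$ at $o$ is the inverse transpose. The orthogonal complement of a $W$-submodule is then a $W$-submodule. For $g\in G$ put
\[
\|v\|_g=\|g^{-1}v\|,\qquad\sigma(g)=\sum_{\gam\in\Gam}\xi(\gam^{-1}g)\,(\gam\cdot0).
\]
These norms are equivariant for the linear action of $\Gam$, and $\sigma:G\to V$ is continuous and equivariant for the affine action. For $w$ in a compact subset of $W$ and $\Gam g$ in a compact subset of $\Gam\bs G$,
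\begin{equation}\label{eq:step}
\|\sigma(gw)-\sigma(g)\|_g\quad\text{is bounded.}
\end{equation}

We claim that there are proper $\Del_i$-invariant affine subspaces $B_i$ and $r>0$ with the following property. For infinitely many $i$, on a set of $x\in\Omega_i$ of measure bounded away from zero, $B_i$ passes within distance $r$ of $\sigma(q_i(x))$ in the norm $\|\cdot\|_{q_i(x)}$. There are two cases.

\emph{Case 1: $\calW_i$ acts trivially on $V/D_i$.} Then $D_i$ is the kernel of a $\calW_i$-invariant linear form $\lambda_i$, and $\Del_i$ preserves every level set of $\lambda_i$. The elements $q_i(x)$ and $j_i(x)g_i$ differ by an element of $G_c$. So the norm of $\lambda_i$ dual to $\|\cdot\|_{q_i(x)}$ does not depend on $x$, and we scale it to be $1$. By \eqref{eq:step} the functions $f_i(x)=\lambda_i(\sigma(q_i(x)))$ on $\Omega_i$ are tame. Take $c_i$ from Lemma~\ref{lem:conc} and put $B_i=\{\lambda_i=c_i\}$.

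\emph{Case 2: $\calW_i$ acts nontrivially on $V/D_i$.} The action has finite kernel because $\calW_i$ is $\Q$-almost simple, so $W_i$ acts nontrivially. We enlarge $D_i$ by adding the fixed space $V^{W_i}$. It remains proper and $\calW_i(\R)$-invariant, and we put $B_i=b_i+D_i$. Let $\pr_i$ be the orthogonal projection with kernel $g_i^{-1}D_i$. It commutes with $W$ and takes values in $V'=(V^W)^\perp$. The map
\[
v_i(x)=\pr_i\Big((j_i(x)g_i)^{-1}\big(\sigma(q_i(x))-b_i\big)\Big)
\]
is well defined on $\Omega_i$, and $\|v_i(x)\|$ is the distance in the claim.

If the claim fails, then $\|v_i\|\to\infty$ in probability. Fix $w\in W$. By \eqref{eq:step} and Proposition~\ref{prop:equi}, the difference $v_i(xw)-w^{-1}v_i(x)$ is bounded in probability. Since $m_i$ is $W$-invariant, any limit of the distributions of $[v_i]$ is a $W$-invariant probability measure on $\bbP(V')$. By (F2), $W$ then fixes a line in $V'$, hence a nonzero vector. This is impossible, and the claim follows.

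We may assume that all $B_i$ have the same dimension $e$. Let $Z$ be the space of affine $e$-planes in $V$. The pairs $\Gam(g,B)$ with $\Gam g$ in a given compact set and $B$ within $\|\cdot\|_g$-distance $r$ of $\sigma(g)$ form a compact set. By the claim and Lemma~\ref{lem:limit}, there is a $\Wb$-map $\nu$ to $\Prob(Z)$. Embed $Z$ in $\bbP(E)$, where $E=\bigwedge^{e+1}(V\oplus\R)\otimes\C$, and apply Proposition~\ref{prop:support}(2). The group $R_0$ contains the translations of $V$, which are unipotent. So they all preserve some proper affine subspace, which is absurd.
\end{proof}

\subsection{The reductive quotient}

\begin{prop}\label{prop:reductive}
For all but finitely many $i$ we have $\bfL_i=j_i(\calW_i)\times\bfR$.
\end{prop}

\begin{proof}
Let $\bfS$ be an almost simple factor of $\bfR$, and suppose that $\bfS\not\le\bfL_i$ for infinitely many $i$. Denote Lie algebras by Gothic letters, and let $E$ be the quotient of the exterior algebra $\bigwedge\mathfrak{l}$ by its subspace of $\bfS$-fixed vectors. This is a representation of $\bfL$ in which $\bfS$ fixes no line.

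If $\bfS$ does not normalize $\mathfrak{l}_i$, the top exterior power of $\mathfrak{l}_i$ gives a $\Del_i$-invariant line in $E$. If it does, then $\mathfrak{s}\cap\mathfrak{l}_i$ is a proper ideal of $\mathfrak{s}$, so $[\mathfrak{s},\mathfrak{l}_i]\subseteq\mathfrak{s}\cap\mathfrak{l}_i=0$. In that case $\Del_i$ acts on $\mathfrak{s}\subseteq E$ through a finite group. Either way $\Del_i$ has a finite orbit of $F$-points in $\bbP(E)$.

Let $\theta$ be the map from $\bfH$ onto the adjoint group of $\bfS$, and take $k$ from Lemma~\ref{lem:place}. By Lemma~\ref{lem:limit} there is a $\Wb$-map $\nu$ to $\Prob(\bbP(E\otimes k))$. The image of $\bfN_\nu$ in $\bfL$ is normal and maps onto the adjoint group of $\bfS$, so it contains $\bfS$. Then $\bfS$ fixes a line, a contradiction. Thus $[\bfR,\bfR]\le\bfL_i$ for large $i$.

Next let $\Gam$ act on $V=H_1(\Gam,\C)$ by translations. It is Zariski dense in $V\times\calG$, since these factors have no nontrivial common quotient. By Proposition~\ref{prop:affine}, the image of $\Del_i$ spans $V$ for large $i$. It then has finite index in the abelianization of $\Gam$, and so is Zariski dense in the torus $\bfR/[\bfR,\bfR]$. This torus and the semisimple group $j_i(\calW_i)$ have no nontrivial common quotient. Hence $\bfL_i/[\bfR,\bfR]$ is their product.
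\end{proof}

\subsection{The unipotent radical}

By Proposition~\ref{prop:reductive}, it remains to show that $\bfU\le\bfH_i$ for all but finitely many $i$. Suppose not. A proper closed subgroup of $\bfU$ has proper image in $\bfU/[\bfU,\bfU]$. The image of $\bfH_i\cap\bfU$ is invariant under $\bfL_i\ge\bfR$, so it is the sum of its intersections with the $\bfR$-isotypic components. After passing to a subsequence, there is therefore one such component $V$ that it meets in a proper subspace $D_i$, of constant dimension $e$.

A Levi decomposition identifies $V\rtimes\bfL$ with a quotient of $\bfH$, and so $\bfH$ acts affinely on $V$. The group $\bfH_i$ acts on $V/D_i$ through the reductive group $\bfL_i$. Hence $\Del_i$ preserves an affine subspace $b_i+D_i$ defined over $F$. If $\bfR$ acts trivially on $V$, this contradicts Proposition~\ref{prop:affine}.

So $\bfR$ acts nontrivially. Since $V$ is isotypic, either some almost simple factor $\bfS$ of $\bfR$ has no nonzero fixed vector in $V$, or $\bfR$ acts by a nontrivial character $\chi$. Let $\theta$ be the map from $\bfH$ onto the adjoint group of $\bfS$ in the first case, and the map onto $\Gm$ given by $\chi$ in the second. Take $k$ from Lemma~\ref{lem:place} and extend scalars to $k$.

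Let $\widehat V=V\oplus k$, with the linear action whose restriction to $V\times\{1\}$ is the affine action. Consider the locally compact $\Gam$-space
\[
Z=\{(D,v)\ :\ D\subset V\text{ a linear subspace of dimension }e,\ \ 0\ne v\in\widehat V/D\}.
\]
The group $\Del_i$ fixes $(D_i,tv_i)$ for every $t\in k^*$, where $v_i$ is the class of $(b_i,1)$. Fix a norm on $\widehat V$ and put $\|v\|_g=\sum_\gam\xi(\gam^{-1}g)\|\gam^{-1}v\|$. This is a continuous, $\Gam$-equivariant family of norms, and we use the same notation for the quotient norms on $\widehat V/D$.

The norms at $g$ and $gw$ are uniformly comparable when $\Gam g$ and $w$ range over compact sets. So the functions $f_i(x)=\log\|v_i\|_{q_i(x)}$ on $\Omega_i$ are tame. Take $c_i$ from Lemma~\ref{lem:conc}, and choose $t_i\in k^*$ with $c_i+\log|t_i|$ bounded. The points $\Gam(g,D,v)$ with $\Gam g$ in a compact set and $\log\|v\|_g$ in a compact interval form a compact set. Hence Lemma~\ref{lem:limit} applies to the fixed points $(D_i,t_iv_i)$, and gives a $\Wb$-map $\nu$ to $\Prob(Z)$.

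Let $\omega_D$ be a generator of $\bigwedge^eD$. The map
\[
(D,v)\longmapsto[\,\omega_D+\omega_D\wedge v\,]\in\bbP\Big({\textstyle\bigwedge^e\widehat V\oplus\bigwedge^{e+1}\widehat V}\Big)
\]
is equivariant and injective over any extension of $k$. By Lemma~\ref{lem:place}, there is then a normal subgroup $\bfN$ of $V\rtimes\bfL$ that is mapped onto the target of $\theta$ and fixes a point $(D,v)\in Z$.

The image of $\bfN$ in $\bfL$ contains a reductive group $\bfC$ with no nonzero fixed vector in $V$: either $\bfS$, or a central torus on which $\chi$ is nontrivial. It follows that $\bfN\ge[\bfN,V]=V$, and so $\bfN\ge V\rtimes\bfC$. If $v\in V/D$, then $v$ is a nonzero $\bfC$-fixed vector in a quotient of $V$, which is impossible. If $v\notin V/D$, then invariance of $v$ under all translations forces $D=V$, which is also impossible. This proves Theorem~\ref{thm:main}. \qed

\section{Applications, examples, and closing remarks}\label{sec:final}

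\subsection{The proof of Theorem~\ref{thm:rich}}

\begin{proof}[Proof of Theorem~\ref{thm:rich}]
Since there is a generic sequence, $\Gam$ is arithmetic \cite{BFMS1,BFMS2}. By Theorem~\ref{thm:main}, the connected normal $k$-subgroup $\bfK_\rho$ of $\bfH$ is proper. So it projects trivially to some $k$-simple factor $\bfH_1$. Let $\rho_1$ be the projection of $\rho$ to $\bfH_1$. Then $\rho_1$ agrees on $\Gam'$ with a $k$-morphism $\alpha:\calG\to\bfH_1$.

The group $\calG(\Z)$ is bounded over every nonarchimedean field, so $k$ is archimedean. The Zariski closures of $\alpha(G)$ and $\alpha(G_c)$ are commuting normal $k$-subgroups of $\bfH_1$, so one of them is trivial. As $\rho_1$ is unbounded, it is the second. Thus $\alpha|_G$ extends $\rho_1|_{\Gam'}$. For $\gam\in\Gam$, the element $\alpha(\gam)^{-1}\rho_1(\gam)$ centralizes the Zariski dense group $\rho_1(\Gam')$, because $\Gam'$ is normal. It is therefore trivial, and $\alpha|_G$ extends $\rho_1$.
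\end{proof}

The extension is trivial on the center of $G$. So the theorem also holds for lattices in $\PO_0(n,1)$ and $\PU(n,1)$, as one sees by taking preimages.

\subsection{The proof of Theorem~\ref{thm:H1}}

\begin{proof}[Proof of Theorem~\ref{thm:H1}]
By \cite{BFMS1,BFMS2} we may assume that $\Gam$ is arithmetic. The space $Z^1$ of cocycles $\Gam\to V$ is finite dimensional. Let $\rho$ be the representation on $E=V\oplus Z^1$ given by $\gam(v,c)=(\gam v+c(\gam),c)$, and let $Y$ satisfy the conclusion of Theorem~\ref{thm:main} for $\rho$.

If $c$ restricts to a coboundary on $\Gam_Y$, then some vector $(v,c)$ is fixed by $\Gam_Y$, and hence by $\bfK_\rho$. The action of $\Gam'$ on the space of $\bfK_\rho$-fixed vectors extends to $\calG$, so it is semisimple. The projection of this space to the trivial module $Z^1$ contains $c$. Therefore $\Gam'$ fixes some vector $(v',c)$, and $c$ is a coboundary on $\Gam'$. Restriction to a finite index subgroup is injective in characteristic zero, so $c$ is a coboundary on $\Gam$. The last assertion is dual to the case $V=\Q$.
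\end{proof}

\subsection{The proof of Theorem~\ref{thm:maps}}

\begin{proof}[Proof of Theorem~\ref{thm:maps}]
The group $\Isom^0(X')$ is the identity component of the real points of an $\R$-simple adjoint group. It is noncompact and $f_*$ is Zariski dense, so $f_*$ is unbounded. The stabilizer of a proper totally geodesic subspace of $X'$ is not Zariski dense, since its Lie algebra is nonzero and proper. So Theorem~\ref{thm:rich} applies, and $f_*$ extends to $\Isom^0(X)$.

By Zariski density the extension is an isomorphism onto $\Isom^0(X')$, and it is induced by a homothety $X\to X'$. Then $f_*\pi_1(M)$ is a lattice inside the discrete group $\pi_1(M')$, so it has finite index. The homothety descends to a finite covering, which is homotopic to $f$ because $M'$ is aspherical.
\end{proof}

\subsection{Examples and a question}

\begin{ex}
Exceptions to Theorem~\ref{thm:main} do occur. Millson found closed arithmetic hyperbolic manifolds containing an embedded, two-sided, nonseparating geodesic hypersurface $Y$ \cite{Millson}. Intersection number with $Y$ is a homomorphism of $\Gam$ onto $\Z$ that is trivial on $\Gam_Y$. By Theorem~\ref{thm:H1}, only finitely many of the infinitely many geodesic hypersurfaces lift to the corresponding infinite cyclic cover.
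\end{ex}

\begin{ex}\label{ex:product}
Let $\Gam$ be an arithmetic real hyperbolic lattice of simplest type that maps onto a nonabelian free group \cite{Lub2}. Take a Zariski dense representation into $\PGL_2(\R)$ that factors through the free group. Its product with the lattice embedding is Zariski dense and geodesically rich, but only one of its two factors extends. So the conclusion of Theorem~\ref{thm:rich} cannot be strengthened for semisimple targets.
\end{ex}

\begin{ex}
Bending gives convex projective structures on many closed arithmetic hyperbolic $n$-manifolds \cite{JM}, and their holonomy is Zariski dense in $\PGL_{n+1}(\R)$ \cite{Benoist}. Such a representation cannot extend to $G$. By Theorem~\ref{thm:rich}, its restriction to almost every geodesic submanifold is still Zariski dense. This includes the geodesic surfaces, however large $n$ is.
\end{ex}

Our proof gives no control on the exceptional submanifolds, and in particular none on how they vary with the representation.

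\begin{qtn}
Can the finitely many proper geodesic submanifolds in Theorem~\ref{thm:main} be chosen to depend only on $\Gam$ and the dimension of $\rho$?
\end{qtn}

\end{document}
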